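# On intersections of symplectic leaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Serre's inequality for the dimension of an intersection holds for closures of symplectic leaves in an arbitrary symplectic variety. It also holds for fixed loci of finite symplectic group actions. No resolution, quotient presentation or compactness is assumed. As a result, the images of two exceptional divisors of a symplectic resolution can meet only in codimension at most four, and a finite group generated by $k$ symplectic reflections of any symplectic singularity already occurs in dimension at most $2k$. The proof spreads each leaf, by the heat flow of a hyperkähler cone metric, into a closed positive form.

## 1. Introduction

### 1.1. Background

Donten-Bury and Wiśniewski [DW] constructed the 81 symplectic resolutions of $\mathbb C^4/G$ for a group $G$ of order 32. The five exceptional divisors are contracted to five surfaces, and any two of these meet only at the origin. For a linear quotient, such a configuration of codimension two strata is possible only in dimension four, because two codimension two subspaces of a vector space meet in codimension at most four.

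A general symplectic singularity has no vector space above it. By Kaledin [Ka] it still has finitely many symplectic leaves, and one can ask whether they obey the same rule. On a smooth variety, the codimension of each component of an intersection is at most the sum of the codimensions [Se]. On singular varieties this fails, even for the singular strata of canonical Gorenstein singularities. For example, take the $d$-dimensional toric singularity given by the cone over $[0,2]\times[0,1]^{d-2}$. Two opposite long edges define codimension two loci of $A_1$ singularities which meet only at the vertex.

### 1.2. The dimension inequality

We show that a symplectic form rules out such examples. Let a finite group $\Gamma$, possibly trivial, act on a symplectic variety $X$ preserving the form. A *$\Gamma$-stratum* is a connected component of $L^H$, where $L$ is a symplectic leaf and $H\subset\Gamma$ is a subgroup. In particular every leaf is a stratum.

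**Theorem 1.1.** *Let $A$ and $B$ be closures of symplectic leaves, or more generally of $\Gamma$-strata, in a symplectic variety $X$. Then every irreducible component $C$ of $A\cap B$ satisfies*
$$\operatorname{codim} C\le \operatorname{codim}A+\operatorname{codim}B .$$

Equality holds in the example of [DW] and, in every dimension, for suitable products.

We call a symplectic automorphism of finite order a *reflection at $x$* if its fixed locus has a codimension two component through $x$.

**Corollary 1.2.** *Let $X$ be a symplectic variety.*

1. *If $E_1,\dots,E_k$ are exceptional prime divisors of a symplectic resolution $\varphi$ of $X$, then every component of $\varphi(E_1)\cap\dots\cap\varphi(E_k)$ has codimension at most $2k$.*
2. *Let $\Gamma$ be a finite group generated by $k$ reflections at a point $x\in X$. Then $\Gamma$ acts faithfully, with a fixed point, on a symplectic singularity of dimension at most $2k$. In particular it has an abelian subgroup whose index is bounded in terms of $k$ alone.*

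The closest earlier result known to us is Marchiafava's version [Ma] of Frankel's theorem [Fr], for quaternionic submanifolds of a smooth positive quaternion-Kähler manifold. Such theorems are proved by varying a shortest geodesic. Our subvarieties are singular and usually lie inside the singular locus, so we take a different route.

We rely on two recent preprints. Odaka [Od], following Namikawa–Odaka [NO] and Xu–Zhuang [XZ], shows that every symplectic singularity is a hyperkähler cone. Guo–Song–Sturm [GSS], following Székelyhidi [Sz], show that singular Kähler metrics with Ricci curvature bounded below define RCD spaces. Both results are stated in Section 2.

### 1.3. Contents of the paper

The theorem reduces to the case of two strata of a hyperkähler cone whose closures meet only at the vertex. To a stratum of codimension $2c$ we attach a $\partial$-closed $(2c,0)$-form on the smooth locus. It is positive in the quaternionic sense of Alesker and Verbitsky [AV], and has Gaussian decay away from the stratum. If the inequality fails, the two forms yield a non-zero closed positive form, not of top degree, with Gaussian decay in all directions. This contradicts the exactness of the symplectic form.

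Section 3 describes the metric completion of the cone and constructs an action of $SU(2)$ on it. Such an action was obtained in [NO] under additional hypotheses. In Section 4 we use it to prove that the heat flow commutes with $\partial$, although the metric is incomplete. In Section 5 we prove that strata are infinitesimally quaternionic, adapting methods of Cheeger–Colding [CC] and Donaldson–Sun [DS], and we construct the forms. Section 6 contains the proofs of 1.1 and 1.2.

### 1.4. Notation

Varieties are complex, and symplectic varieties are understood in the sense of Beauville [Be]. The smooth locus of $Y$ is $Y_{\rm reg}$. Tensors and their derivatives are taken on $Y_{\rm reg}$, but "locally bounded" refers to the topology of $Y$.

We write $\Delta=\operatorname{div}\nabla$ and $d^cw=-dw\circ I$. Thus, for real functions, $w+i\chi$ is holomorphic exactly when $d\chi=d^cw$. A *test form* is a smooth form with compact support in $Y_{\rm reg}$.

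## 2. Preliminaries

### 2.1. Leaves and strata

Let $\Gamma$ act faithfully on $X$. Then $X/\Gamma$ is symplectic and $X\to X/\Gamma$ is quasi-étale.

Let $x$ be a point of a leaf $L$, with stabilizer $H$. The Hamiltonian fields of $\Gamma$-invariant functions span $T_x(L^H)$. Hence the orbit of $x$ under their flows is a dense open subset of a stratum. It is also a connected component of the preimage of a leaf of $X/\Gamma$. The closure of any $\Gamma$-stratum is a finite union of such orbits. Therefore the components of $A\cap B$ in Theorem 1.1 are again closures of $\Gamma$-strata.

Let $S\subset L^H$ be a stratum of dimension $2m$, and $y\in S$. Its image in $X/H$ is a leaf. By the Darboux–Weinstein construction there are $H$-invariant holomorphic functions $z_1,\dots,z_{2m}$ near $y$ with the standard constant Poisson brackets. Their Hamiltonian fields $X_i$ commute. The flows identify a neighbourhood of $y$ with a product
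$$U\times\Sigma,\qquad U\subset\mathbb C^{2m},\tag{2.1}$$
in which $S$ is $U\times\{y\}$. For smooth points $\sigma\in\Sigma$, the slices $U\times\{\sigma\}$ lie in $X_{\rm reg}$, and their tangent spaces are spanned by the $X_i$.

### 2.2. Hyperkähler cones

A *hyperkähler cone* is an affine symplectic variety $(Y,\omega)$ of dimension $2n$ with the following data.

* An effective action of an algebraic torus $\mathbb T$, and a vector $\xi$ generating its compact torus $\mathbb T_c$. All non-constant eigenfunctions have positive $\xi$-weight.
* A $\mathbb T_c$-invariant hyperkähler cone metric $(g,I,J,K)$ on $Y_{\rm reg}$ with holomorphic symplectic form $\omega$. If $r$ is the radius and $\rho=r^2/2$, then $\operatorname{Hess}\rho=g$ and $\xi=I\nabla\rho$.

We require that $\rho$ extend to a locally bounded plurisubharmonic function on $Y$, comparable with a continuous proper function of the same homogeneity. We put $N=4n$.

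**Theorem 2.2** ([Od, Cor. 1.4 and Lemma 2.1]). *Every germ of a symplectic variety is analytically isomorphic to the germ of a hyperkähler cone at its vertex.*

The isomorphism can be chosen symplectic, because the symplectic structure of a germ is unique up to isomorphism, see the appendix of [XZ].

The quotient of a hyperkähler cone by a finite group preserving $\omega$ and $\rho$ is a hyperkähler cone. The group $\pi_1(Y_{\rm reg})$ is finite [Br], and the corresponding quasi-étale cover is a hyperkähler cone as well. Indeed, the pulled back potential is locally bounded and solves the Calabi–Yau equation, so it is smooth on the smooth locus by [Ng].

**Lemma 2.3.** *Let $Z\subset Y$ be an irreducible closed subvariety, and let $Z^\circ\subset Z$ be a smooth Zariski open subset on which $dd^c\rho$ is a continuous Kähler form. Then $Z^\circ\cap\{r<R\}$ has finite volume. On this set there are smooth functions $0\le\chi_k\le1$ which vanish near $Z\setminus Z^\circ$, tend to $1$, and satisfy $\int|d\chi_k|^2\to0$.*

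*Proof.* Take equations $f_i$ of $Z\setminus Z^\circ$, scaled to be small, and put $w=-\log(-\log\sum|f_i|^2)$. Then $w$ is plurisubharmonic and $dw\wedge d^cw\le dd^cw$. Since $\rho$ is bounded, the Chern–Levine–Nirenberg inequalities on a resolution of $Z$ show that the volume and $\int|dw|^2$ are finite. Compose $w+k$ with a fixed smooth step function. ∎

Thus the singular set of $Y$ has zero capacity. Locally bounded solutions, or subsolutions, of the Laplace equation on $Y_{\rm reg}$ are weak solutions, or subsolutions, across it. Also, by truncating and cutting off, one sees that test forms are dense in the space $W^{1,2}$ of forms $\alpha$ with $\alpha,\nabla\alpha\in L^2$.

**Theorem 2.4** ([GSS, Thm. 1.1], see also [Sz]). *Let $\overline Y$ be a normal projective klt variety. Consider a closed positive $(1,1)$-current in a Kähler class, with bounded potentials, which is a smooth Kähler metric on $\overline Y_{\rm reg}$. Assume that its volume density is in $L^p$ for some $p>1$, and that its Ricci current is bounded below by a multiple of the metric. Then the metric completion of $\overline Y_{\rm reg}$ is a non-collapsed RCD space, naturally homeomorphic to $\overline Y$.*

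### 2.3. Positive forms

The structure $J$ defines a parallel antilinear isometry $j$ of $\Lambda^{1,0}$ with $j^2=-1$. We normalize it and the Hermitian product so that $\omega=\sum e_a\wedge je_a$ for an orthonormal basis $(e_a,je_a)$. The Poisson pairing of $\theta,\theta'\in\Lambda^{1,0}$ is then $\pm\langle\theta',j\theta\rangle$.

A $(2p,0)$-form is *positive* (strongly positive in [AV]) if it is a sum of forms
$$\theta_1\wedge j\theta_1\wedge\dots\wedge\theta_p\wedge j\theta_p .$$
Positive forms make a parallel closed convex cone, and products of positive forms are positive. If $\alpha\neq0$ is positive of degree $2p$, then $\alpha\wedge\omega^{n-p}$ is a strictly positive multiple of $\omega^n$.

Under the real pairing $\operatorname{Re}(\alpha\wedge\beta/\omega^n)$, the dual of the positive cone in degree $2(n-m)$ is
$$\mathcal D_m=\{\beta\in\Lambda^{2m,0}:\ \operatorname{Re}(\beta|_V/\omega^m|_V)\ge0\ \text{ for all quaternionic } V,\ \dim_{\mathbb C}V=2m\}.$$

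**Lemma 2.5.** *Let $\theta_1,\dots,\theta_{2m}$ have the standard Poisson pairings, and let $G$ be their Gram matrix. Then $\det G\ge1$, with equality exactly when their span is $j$-invariant.*

*Proof.* For $\Theta=\theta_1\wedge\dots\wedge\theta_{2m}$ we have $1=|\langle\Theta,j\Theta\rangle|\le|\Theta|^2=\det G$. Equality means that $j\Theta$ is proportional to $\Theta$. ∎

## 3. The metric geometry of the cone

In Sections 3–5, $Y$ is a hyperkähler cone. The fields $\xi_I=\xi$, $\xi_J=J\nabla\rho$ and $\xi_K=K\nabla\rho$ are Killing, have length $r$, preserve $r$, and span a copy of $\mathfrak{su}(2)$.

### 3.1. The completion

**Lemma 3.1.** *The torus $\mathbb T$ has rank one.*

*Proof.* The torus acts on $\omega$ by a character $\tau$, with $\tau(\xi)=2$. Let $P$ be the set of $\zeta\in\operatorname{Lie}\mathbb T_c$ with $\tau(\zeta)=2$ for which all weights of $\mathbb C[Y]$ are non-negative. It is a rational polyhedron containing no line.

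Along the flow of $-I\zeta$ the function $\rho$ is convex, with derivative $g(\xi,\zeta)$. The weights of $\zeta$ are non-negative exactly when all backward orbits are bounded. So this happens exactly when $g(\xi,\zeta)\ge0$ on $Y_{\rm reg}$.

Let $\eta\in\ker\tau$. It preserves $\rho,I,J,K$, hence commutes with $\xi_I,\xi_J,\xi_K$. Put $\mu_I=g(\eta,\xi_I)/r^2$ and $\mu_K=g(\eta,\xi_K)/r^2$. The map $(\mu_I,\mu_K)$ sends $\xi_J$ to a non-zero multiple of the rotation field of $\mathbb R^2$. The field $\xi_J$ is bounded and divergence free on $\{r<1\}$, so Lemma 2.3 gives
$$\int_{r<1}\xi_J\big(F(\mu_I,\mu_K)\big)=0\qquad\text{for } F\in C_c^\infty(\mathbb R^2).$$
Thus the push-forward of the volume is rotation invariant. In particular $1+\mu_I\ge0$ everywhere if and only if $1-\mu_I\ge0$ everywhere.

This says that $P$ is symmetric about $\xi$. Hence $P$ is a polytope and $\xi$ is the midpoint of two of its vertices. So $\xi$ is rational. ∎

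**Proposition 3.2.** *The metric completion of $Y_{\rm reg}$ is a non-collapsed $\mathrm{RCD}(0,N)$ space, naturally homeomorphic to $Y$.*

*Proof.* Let $t\in\mathbb T=\mathbb C^*$ multiply $r$ by $|t|^\kappa$, with $\kappa>0$. Put
$$\overline Y=((Y\times\mathbb C)\setminus0)/\mathbb C^*,$$
with weight one on $\mathbb C$. This is a projective klt compactification of $Y$.

Let $s=\log\rho$. Choose $\phi(s)$ with $\phi',\phi''>0$, equal to $e^s$ for $s\ll0$ and to $\log(1+e^{s/\kappa})+{\rm const}$ for $s\gg0$. Then $dd^c\phi$ extends to a current with bounded potentials in an ample class. It is a smooth metric on $\overline Y_{\rm reg}$, and near the vertex it is the cone metric.

Its volume form is a constant times $h(s)\,\omega^n\wedge\bar\omega^n$, where
$$h=(\phi')^{2n-1}\phi''e^{-2ns}.$$
The function $h$ is constant for $s\ll0$. For $s\gg0$, the function $\log h+(2n+1/\kappa)s$ is smooth in $e^{-s/\kappa}$. It follows that the volume form is comparable with an adapted measure on $\overline Y$. Its density is therefore in $L^p$, since $\overline Y$ is klt. It also follows that
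$$|(\log h)'|\le C\phi',\qquad |(\log h)''|\le C\phi''.$$
Hence the Ricci form is bounded by a multiple of the metric. The lower bound extends to currents, because the potentials are bounded.

Theorem 2.4 now applies. It identifies the completion with $Y$ near the vertex, hence everywhere by scaling. The completion is the tangent cone of $\overline Y$ at the vertex, so it is $\mathrm{RCD}(0,N)$. ∎

In particular $r$ is continuous on $Y$. We will use the following standard properties of such spaces, see [Gi], [Ji], [JLZ], [MN].

* **(R1)** Balls of radius $R$ have volume comparable with $R^N$. The Bishop–Gromov and Laplacian comparison theorems hold, as do the Sobolev, Poincaré and mean value inequalities. There are cut-off functions with bounded gradient and Laplacian.
* **(R2)** The heat kernel is continuous and satisfies $0<H_t(x,y)\le Ct^{-N/2}e^{-d(x,y)^2/5t}$. The heat flow satisfies $|\nabla P_tf|^2\le P_t|\nabla f|^2$. Harmonic functions, in particular holomorphic ones, are locally Lipschitz.
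* **(R3)** If $f\in W^{1,2}_{\rm loc}$ and $\Delta f\in L^2_{\rm loc}$, then $\operatorname{Hess}f\in L^2_{\rm loc}$. Bochner's inequality holds weakly.
* **(R4)** Let $f$ be locally bounded with $\Delta f\ge-C$, and put $f(y)=\limsup_{x\to y}f(x)$, where $x\in Y_{\rm reg}$. Then the average of $|f-f(y)|$ over $B(y,\epsilon)$ tends to $0$. This is a consequence of the weak Harnack inequality.

### 3.2. Rotating the complex structures

**Proposition 3.3.** *The fields $\xi_I,\xi_J,\xi_K$ generate an isometric action of $SU(2)$ on $Y_{\rm reg}$. It is transitive on the sphere of complex structures.*

*Proof.* The link $M=\{r=1\}$ is a compact RCD space [Ke]. Its Laplacian has finite dimensional eigenspaces consisting of Lipschitz functions, whose span is dense in $C(M)$ and in $W^{1,2}(M)$.

Each of our fields takes an eigenfunction to a bounded solution of the same equation on the smooth part of $M$, hence to an eigenfunction. The fields are skew-symmetric by Lemma 2.3. We obtain a unitary representation $U$ of $SU(2)$ on $L^2(M)$ which commutes with the Laplacian. Its generators act on $W^{1,2}(M)$ by differentiation.

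By the Leibniz rule, $U(f_1\cdots f_k)=Uf_1\cdots Uf_k$ for eigenfunctions $f_i$. So $U$ preserves all $L^{2p}$ norms on their span, hence the supremum norm, and acts by automorphisms of the algebra $C(M)$. The corresponding homeomorphisms preserve the measure and the Dirichlet form, so they are isometries. We extend them radially to $Y$.

It remains to see that they preserve $Y_{\rm reg}$. Suppose that $y$ has a neighbourhood $B$ isometric to a smooth Riemannian ball. The tensor $I$ is parallel outside a closed subset of $B$ of zero capacity, so it extends to a parallel complex structure on $B$. Regular functions on $Y$ are Lipschitz and almost everywhere holomorphic on $B$, hence holomorphic. Thus $B\to Y$ is a holomorphic homeomorphism onto an open subset of a normal variety. It is an isomorphism onto its image, and $y\in Y_{\rm reg}$. ∎

## 4. The heat flow on forms

Let $P_t=e^{-t\nabla^*\nabla}$ be the semigroup on $(q,0)$-forms defined by the quadratic form $\|\nabla\alpha\|^2$ on $W^{1,2}$. By the Feynman–Kac formula it preserves every parallel closed convex cone, and
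$$|P_t\alpha|\le P_t|\alpha|.$$

**Proposition 4.1.** *For every test form $\alpha$ of type $(q,0)$ we have $\partial P_t\alpha=P_t\partial\alpha$.*

*Proof.* Write $T^*Y_{\rm reg}\otimes\mathbb C=\mathbb C^2\otimes E$, with $\mathbb C^2$ trivial. For $h\in(\mathbb C^2)^*$ let
$$\nabla_h:\Lambda^qE\to E\otimes\Lambda^qE$$
be the corresponding component of $\nabla$, and let $d_h$ be its alternation.

A unit vector $h$ determines a complex structure $I_h$ in our sphere and an identification $\Lambda^qE=\Lambda^{0,q}_{I_h}$. Under it $d_h=\bar\partial$ and $\nabla_{h'}=\nabla^{1,0}$, where $h\mapsto h'$ is the antilinear quaternionic structure of $(\mathbb C^2)^*$. The operator $\partial$ corresponds to $I_h=-I$. Since $g$ is Ricci flat,
$$\|d_h\alpha\|^2+\|d_h^*\alpha\|^2=\tfrac12\|\nabla\alpha\|^2\qquad\text{for }\alpha\in W^{1,2}.\tag{4.2}$$

Let $D_h$ be the closure of $d_h$ on test forms, and let $\Box_h=D_hD_h^*+D_h^*D_h$. We will prove that
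$$\operatorname{Dom}D_h\cap\operatorname{Dom}D_h^*=W^{1,2}.\tag{4.3}$$
Then $\Box_h=\frac12\nabla^*\nabla$ as self-adjoint operators. The proposition follows, because $D_h$ commutes with functions of $\Box_h$.

*Step 1. If $v=D_h\alpha$ lies in $\operatorname{Dom}D_h^*$, then $\nabla_{h'}v\in L^2$.*

By Proposition 3.3 we may assume that $I_h=I$. Choose a dense affine open subset of $Y_{\rm reg}$. Test forms supported in it are a core for $D_h$, by Lemma 2.3. Exhaust it by relatively compact smooth pseudoconvex domains $\Omega_k$.

Let $\alpha_k$ be the orthogonal projection of $\alpha$, for the graph norm, to the closure of $C_c^\infty(\Omega_k)$. Then $\alpha_k\to\alpha$ and $v_k=\bar\partial\alpha_k\to v$. On $\Omega_k$ the form $v_k$ is in the kernel of the minimal extension of $\bar\partial$, and in the sense of distributions
$$\bar\partial^*v_k=D_h^*v+\alpha-\alpha_k .$$
So its conjugate Hodge dual is in the form domain of the $\bar\partial$-Neumann problem. The Morrey–Kohn formula [Si] has no curvature term here, and its boundary term is non-negative. It gives
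$$\|\nabla^{1,0}v_k\|_{\Omega_k}\le\|D_h^*v+\alpha-\alpha_k\|.$$
Now let $k\to\infty$.

*Step 2. Proof of (4.3), by induction on the degree, for all $h$ at once.*

In degree $0$ it follows from (4.2). Assume it in degree $q$. Then $\Box=\Box_h$ is independent of $h$ in that degree. For $\alpha\in\operatorname{Dom}\Box$, Step 1 gives $\nabla_{h'}d_h\alpha\in L^2$ for every $h$. The tensors $h'\otimes h$ span the whole tensor square of $(\mathbb C^2)^*$. Hence $\nabla_ad_b\alpha\in L^2$ for all $a,b$, that is, $D_h\alpha\in W^{1,2}$.

Fix $h$ and write $D=D_h$. For $w\in\operatorname{Dom}D^*$ of degree $q+1$ it follows that
$$w-(1+DD^*)^{-1}w=D(1+\Box)^{-1}D^*w\in W^{1,2}.\tag{4.4}$$
Let $v\in\operatorname{Dom}D\cap\operatorname{Dom}D^*$, and choose test forms $w_k\to v$ in the graph norm of $D$. By (4.4) the forms $(1+DD^*)^{-1}w_k$ lie in $W^{1,2}$. They converge to $(1+DD^*)^{-1}v$, together with their images under $D$ and $D^*$. By (4.2) the limit lies in $W^{1,2}$. Applying (4.4) to $v$ gives $v\in W^{1,2}$. ∎

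## 5. The form associated to a stratum

### 5.1. Leaves are quaternionic

Fix $y\in Y$, and consider germs at $y$ of bounded $(1,0)$-forms $\theta$ with $\nabla^*\nabla\theta=0$. They satisfy $\Delta|\theta|^2=2|\nabla\theta|^2$. By (R4) and polarization, the products $\langle\theta,\theta'\rangle$ have limits in the mean at $y$. Let $F_y$ be the quotient of the space of germs by the kernel of this Hermitian form. It inherits the operator $j$, and differentials of holomorphic functions define elements of it.

**Proposition 5.1.** *If the leaf through $y$ has dimension $2m$, then $\dim F_y=2m$.*

*Proof.* The forms $dz_i$ are independent in $F_y$, since their Poisson pairing is non-degenerate. Suppose that $\dim F_y>2m$. Choose germs $\theta_1,\dots,\theta_{2m+2}$ giving an orthonormal basis of a $j$-invariant subspace. Their Poisson pairings converge in the mean at $y$ to an invertible matrix.

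We work in the metric $\epsilon^{-2}g$, still denoted by $g$, with potential $\rho_\epsilon=\epsilon^{-2}\rho$. We rescale the $\theta_a$ and the Poisson bracket so that their norms are unchanged. Let $d$ be the distance from $y$, and $B_R=\{d<R\}$. Unless stated otherwise, limits are taken as $\epsilon\to0$, on each fixed $B_R$. We will construct holomorphic functions $f_a$ on $B_2$ such that
$$df_a-\theta_a\to0\quad\text{in }L^2(B_1).\tag{5.2}$$
The holomorphic functions $\{f_a,f_b\}$ then converge in $L^1(B_1)$ to the entries of an invertible matrix. By the mean value inequality the same holds at $y$. This is impossible, as the Poisson structure has rank $2m$ at $y$.

*Step 1. Approximate cone structure.* Integrating $\Delta(|\theta_a|^2-1)=2|\nabla\theta_a|^2$ against a cut-off function shows that $\nabla\theta_a\to0$ in $L^2$.

The measure $\mu=N-\Delta(d^2/2)$ is non-negative. Testing it against radial functions gives $\mu(B_R)\le CR^N$. It also gives $\mu(B_R)\to0$, since the volume ratios at $y$ have a limit. Put $u=P_1(d^2/2)-N$. Then
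$$|\nabla u|\le C(1+d),\qquad\Delta u=N-P_1\mu,\qquad u-d^2/2=-\int_0^1P_t\mu\,dt .$$
Hence $\Delta u\to N$ and $u-d^2/2\to0$ uniformly. Integrating by parts, $u-d^2/2\to0$ in $W^{1,2}$ as well, so $|\nabla u|^2-2u\to0$ in $L^1$. Bochner's inequality reads
$$\tfrac12\Delta(|\nabla u|^2-2u)\ge|\operatorname{Hess}u-g|^2+\Delta u-N+\langle\nabla\Delta u,\nabla u\rangle .$$
Integrating it against a cut-off function shows that $b=|\operatorname{Hess}u-g|$ tends to $0$ in $L^2$.

*Step 2. A weighted estimate.* Let $\delta_u$ be the adjoint of the exterior derivative for the weight $e^{-u}$. We claim that for fixed $R$ and small $\epsilon$, every real $1$-form $v\in W^{1,2}$ supported in $B_{R}$ satisfies
$$\int|v|^2e^{-u}\le2\int(|dv|^2+|\delta_uv|^2)e^{-u}.\tag{5.3}$$

By the weighted Bochner formula, the integral on the right equals $\int(|\nabla v|^2+\operatorname{Hess}u(v,v))e^{-u}$. It therefore suffices to show that $\int b\varphi^2\to0$, uniformly for functions $\varphi$ supported in $B_R$ with $\|\varphi\|_{W^{1,2}}=1$.

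Testing Bochner's inequality against $\varphi^2$, and using that $\nabla u$ and $\Delta u$ are bounded, gives $\|b\varphi\|_{L^2}\le C_R$. By the Sobolev inequality there is $\gamma>0$ such that for every $M$
$$\int b\varphi^2\le M^2\int_{B_R}b+\|b\varphi\|_{L^2}\,\|\varphi\,1_{|\varphi|>M}\|_{L^2}\le M^2o(1)+C_RM^{-\gamma}.$$
This proves (5.3).

*Step 3. A conjugate function.* We claim that there are real functions $\chi$ with
$$d^c(\rho_\epsilon-u)-d\chi\to0\quad\text{in }L^2 .\tag{5.4}$$

Put $a(\epsilon)=\inf_\chi\int_{B_1}|d^c\rho_\epsilon-d\chi|^2$. The same infimum over $B_{2R}$ equals $(2R)^{N+2}a(2R\epsilon)$.

Among the forms $v=d^c(\rho_\epsilon-u)-d\chi$ on $B_{2R}$, take the one minimizing $\int|v|^2e^{-u}$. It satisfies $\delta_uv=0$, and it is locally in $W^{1,2}$ by (R3). Since $\operatorname{Hess}\rho_\epsilon=g$, we have $|dv|\le Cb$.

Let $\eta=(e^{-d/4}-e^{-R/4})_+$, so that $|\nabla\eta|^2\le(\eta^2+e^{-R/2})/8$. Apply (5.3) to $\eta v$ and absorb the term containing $\eta^2$. We obtain
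$$\int\eta^2|v|^2e^{-u}\le o(1)+e^{-R/2}\int_{B_R}|v|^2e^{-u}\le o(1)+CR^{N+2}e^{-R/2}\big(1+a(2R\epsilon)\big),$$
with $C$ independent of $R$ and $\epsilon$.

For one large $R$ this gives $a(\epsilon)\le C'+\frac12a(2R\epsilon)$ for all small $\epsilon$. By iteration $a$ is bounded. Returning to the estimate and letting $R\to\infty$ slowly with $\epsilon$, we get (5.4).

*Step 4. Holomorphic functions.* Put $F=\rho_\epsilon-u+i\chi$, $h_0=1$ and $h_a=\theta_a(\nabla u)$. By Steps 1 and 3,
$$\bar\partial F\to0\quad\text{and}\quad dh_a-\theta_a\to0\quad\text{in }L^2 .$$
Regard functions as sections of the trivial bundle with norm $|s|_*=|s|e^{-\rho_\epsilon}$. Its curvature is a fixed multiple of the Kähler form, and $|e^F|_*=e^{-u}$.

Cut off $h_ae^F$ at a radius tending slowly to infinity. The $\bar\partial$ of the result tends to $0$ in $L^2$. The manifold $Y_{\rm reg}$ admits a complete Kähler metric and $g$ is Ricci flat, so Hörmander's estimate [De, VIII.6.1] applies with a constant independent of $\epsilon$. We get holomorphic functions $s_a$ with
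$$|s_a-h_ae^F|_*\to0\quad\text{in }L^2.$$
They extend to $Y$ by normality.

As in [DS, Prop. 2.1], the functions $|s_a|_*$ and $|\nabla s_a|_*$ satisfy $\Delta f\ge-Cf$. They are locally bounded by (R2). The Caccioppoli and mean value inequalities bound them uniformly on $B_3$. Hence $|s_0|_*$ is uniformly Lipschitz, and $|s_0|_*-e^{-u}\to0$ uniformly on $B_2$.

So $f_a=s_a/s_0$ is holomorphic on $B_2$, and both $f_a-h_a$ and $\bar\partial(f_a-h_a)$ tend to $0$ in $L^2$. Since $\|\partial w\|=\|\bar\partial w\|$ for compactly supported functions, (5.2) follows. ∎

### 5.2. Restriction of forms

From now on $S\subset Y$ is a stratum of dimension $2m$, for a finite group $H$ preserving $\omega$ and $\rho$. Call a smooth $(q,0)$-form $\beta$ *tame* if $\beta$ and $\nabla^*\nabla\beta$ are locally bounded. Parallel forms are tame, and so is $P_t\alpha$ for a test form $\alpha$.

**Lemma 5.5.** *In a chart (2.1), let $\sigma\to y$ through smooth points of $\Sigma$.*

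1. *The tangent spaces of $U\times\{\sigma\}$ become quaternionic. The induced metrics converge to a continuous Kähler metric on $S$ with potential $\rho$. Its volume form is a constant multiple of $\omega^m\wedge\bar\omega^m$.*
2. *If $\beta$ is tame, its restrictions to $U\times\{\sigma\}$ converge locally uniformly to a continuous form $\beta_S$, independent of the chart.*

*In particular, if $\beta$ and $\partial\beta$ are tame, then $\partial(\beta_S)=(\partial\beta)_S$ as distributions.*

*Proof.* Let $G$ be the Gram matrix of the $dz_i$, and let $G(y)$ be its limit in the mean. Apply Proposition 5.1 to $Y/H$. The $dz_i$ span the $j$-invariant space $F_y$ of that quotient, so $\det G(y)=1$ by Lemma 2.5.

By (R4), every limit point $G'$ of $G(x)$, as $x\to y$, satisfies $G'\le G(y)$. It also satisfies $\det G'\ge1$. Hence $G'=G(y)$. Thus $G$ extends continuously to every point of $S$. The metric identifies $X_i$ with $\pm j\,dz_i$, so (1) follows from Lemma 2.5.

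The coefficients of the restriction of $\beta$ are functions $\langle\beta,\tau\rangle$, where $\tau=\pm j(dz_{i_1}\wedge\dots\wedge dz_{i_q})$. The form $\tau$ is tame, because holomorphic forms on a Ricci flat Kähler manifold satisfy $\nabla^*\nabla=0$. Moreover $|\tau|^2$ is continuous at $y$.

Let $c$ be the limit in the mean of $\langle\beta,\tau\rangle$. Applying (R4) to $|\tau+s\beta|^2$ gives
$$\limsup_{x\to y}\operatorname{Re}\big(s(\langle\beta,\tau\rangle-c)\big)\le C|s|^2\qquad\text{for all }s\in\mathbb C .$$
Hence $\langle\beta,\tau\rangle\to c$. This holds at every point of $S$, which proves the convergence.

Finally, the class in $F_y$ of the differential of an $H$-invariant holomorphic function is determined by its brackets with the $z_i$ at $y$. So it is determined by its restriction to $T_yS$. This gives independence of the chart. ∎

### 5.3. Spreading a stratum

**Proposition 5.6.** *There are smooth $(2n-2m,0)$-forms $T_S^t$, for $t>0$, such that*
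$$\int_{Y_{\rm reg}}T_S^t\wedge\alpha\wedge\bar\omega^n=\int_S(P_t\alpha)_S\wedge\bar\omega^m\tag{5.7}$$
*for all test forms $\alpha$ of type $(2m,0)$. They solve the heat equation, are positive and $\partial$-closed, and satisfy*
$$|T_S^t(x)|\le C_t\,(1+r(x))^{4m}\,e^{-d(x,S)^2/10t}.$$

*Proof.* Let $\nu$ be the volume measure of $S$. By Lemmas 2.3 and 5.5 and homogeneity, $\nu\{r<R\}=CR^{4m}$. Since $|(P_t\alpha)_S|\le P_t|\alpha|$, formula (5.7) defines a form with
$$|T_S^t(x)|\le C\int_SH_t(x,y)\,d\nu(y).$$
The stated bound follows from (R2). The form solves the heat equation as a distribution, so it is smooth.

If $\alpha$ takes values in the cone $\mathcal D_m$, so does $P_t\alpha$. By Lemma 5.5(1), the right side of (5.7) then has non-negative real part. By duality $T_S^t$ is positive.

Let $\alpha=\partial\gamma$ for a test form $\gamma$. By Proposition 4.1 and Lemma 5.5,
$$(P_t\alpha)_S=\partial(P_t\gamma)_S .$$
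Both restricted forms are bounded and have Gaussian decay. Stokes' theorem on $S$, with the cut-off functions of Lemma 2.3, shows that the right side of (5.7) vanishes. Hence $\partial T_S^t=0$. ∎

## 6. Intersections of strata

### 6.1. Strata meeting only at the vertex

**Lemma 6.1.** *Let $\Theta$ be a smooth, positive, $\partial$-closed form of type $(2n-2k,0)$ on $Y_{\rm reg}$, with $k\ge1$. If $|\Theta|\le Ce^{-\delta r^2}$ for some $\delta>0$, then $\Theta=0$.*

*Proof.* Contraction with the Euler field gives a holomorphic $1$-form $\theta$ with $\partial\theta=\omega$ and $|\theta|\le Cr$. Then
$$\Theta\wedge\omega^k\wedge\bar\omega^n=d(\Theta\wedge\theta\wedge\omega^{k-1}\wedge\bar\omega^n).$$
The integral vanishes by Lemma 2.3. The left side is non-negative, and strictly positive wherever $\Theta\ne0$. ∎

**Proposition 6.2.** *Let $Y$ be a hyperkähler cone such that $Y_{\rm reg}$ is simply connected and has no non-zero parallel vector field. Let $S_1,S_2$ be strata, of dimensions $2m_1,2m_2$, whose closures meet only at the vertex. Then $m_1+m_2\le n$.*

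*Proof.* Suppose that $m_1+m_2>n$, and put $T_l=T_{S_l}^t$. The links of the two closures are disjoint compact sets, so $d(x,S_1)+d(x,S_2)\ge\delta r(x)$ for some $\delta>0$. Hence $|T_1||T_2|$ has Gaussian decay. When the holonomy is $Sp(n)$, the form used below is simply $T_1\wedge T_2$. In general we first remove the factors in which the strata are too small.

*Step 1. Ranks.* By the local de Rham decomposition and Berger's classification, the holonomy group is $\prod_{i=1}^sSp(n_i)$. Write $\omega=\sum\omega_i$ and $\Lambda^{1,0}=\bigoplus E_i$ accordingly. For a set $Q$ of indices, let $\omega_Q$, $E_Q$ and $n(Q)$ denote the sums over $i\in Q$.

The restrictions of the $\omega_i$ to $S_l$ are locally uniform limits of holomorphic forms, hence holomorphic. So at a general point of $S_l$ all the $\omega_Q$ attain their maximal ranks, say $2p_l(Q)$. By Lemma 5.5, the tangent space at that point, with these forms, is modelled on a quaternionic subspace $V\subset\bigoplus\mathbb H^{n_i}$. The number $p_l(Q)$ is the quaternionic dimension of the projection of $V$ to the factors in $Q$. Thus $p_l$ is the rank function of a polymatroid of rank $m_l$.

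Let $a=(a_i)$ be an integral base of this polymatroid. By Rado's theorem we can choose $a_i$ coordinates on each $\mathbb H^{n_i}$ which together give coordinates on $V$. So $\omega^a=\prod\omega_i^{a_i}$ does not vanish on $V$. Since $P_t$ commutes with multiplication by parallel forms, (5.7) gives
$$T_l\wedge\omega^a>0\ \text{ everywhere},\qquad T_l\wedge\omega_Q^{\,p_l(Q)+1}=0 .\tag{6.3}$$

*Step 2. The product.* Choose $Q$, possibly empty, which maximizes $n(Q)-p_1(Q)-p_2(Q)$. Let $Q'$ be its complement.

The positive form $T_l\wedge\omega_Q^{p_l(Q)}$ is killed by $\omega_Q$. The same is then true for each of its decomposable positive summands, so each of them is divisible by the top form of $E_Q$. Therefore
$$T_l\wedge\omega_Q^{p_l(Q)}=\omega_Q^{n(Q)}\wedge T_l',$$
where $T_l'$ is a positive section of $\Lambda E_{Q'}$. It solves the heat equation, and $\omega_Q^{n(Q)}\wedge\partial T_l'=0$. At time $t=1$ put
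$$\Theta=\omega_Q^{n(Q)}\wedge T_1'\wedge T_2' .$$
This form is positive and $\partial$-closed, and has Gaussian decay. Its degree is $2n-2k$, where
$$k=(m_1+m_2-n)+\big(n(Q)-p_1(Q)-p_2(Q)\big)\ge1 .$$
By Lemma 6.1, $\Theta=0$.

*Step 3. The contradiction.* Fix $x\in Y_{\rm reg}$ and a holonomy frame $e_0$ at $x$. For a frame $e$ in the holonomy bundle, consider the coefficient of $\omega^n$ in
$$\omega_Q^{n(Q)}\wedge e^{-1}T_1'(t)\wedge e_0^{-1}T_2'(1)\wedge\omega^k .$$
As a function of $(e,t)$ it is a non-negative solution of the horizontal heat equation, and it vanishes at $(e_0,1)$. By Bony's maximum principle [Bo] it vanishes at time $1$ on the whole holonomy bundle.

So the product of $T_2'(x)$ with every holonomy translate of $T_1'(x)$ is zero. Hence the averages of $T_1'(x)$ and $T_2'(x)$ over the holonomy group have zero product. These averages are non-negative combinations of monomials in the $\omega_i$, $i\in Q'$.

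On the other hand, the choice of $Q$ gives
$$n(R)\le\big(p_1(Q\cup R)-p_1(Q)\big)+\big(p_2(Q\cup R)-p_2(Q)\big)\qquad\text{for all }R\subset Q' .$$
By Edmonds' theorem on sums of polymatroids [Sc, Ch. 44–46], the contractions of $p_1$ and $p_2$ by $Q$ have integral bases $a$ and $b$ with $a_i+b_i\ge n_i$ for all $i\in Q'$. Complete them to bases of $p_1$ and $p_2$. By (6.3), the two averages contain, with positive coefficients, the monomials
$$\prod_{i\in Q'}\omega_i^{n_i-a_i}\qquad\text{and}\qquad\prod_{i\in Q'}\omega_i^{n_i-b_i}.$$
The product of these monomials is non-zero, a contradiction. ∎

### 6.2. Proof of the main theorem

**Lemma 6.4.** *A hyperkähler cone splits canonically as $W\times Y_0$. Here $W$ is a symplectic vector space, and $Y_0$ is a point or a hyperkähler cone without non-zero parallel vector fields. The vertex of $Y_0$ is a leaf.*

*Proof.* A non-constant homogeneous function $f$ is locally Lipschitz, so its weight is at least $1$. If the weight is $1$, then $|df|^2$ is subharmonic and homogeneous of degree $0$. It is constant by (R4), so $df$ is parallel. Conversely, contracting a parallel $(1,0)$-form with the Euler field gives a function of weight $1$ with that differential.

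The space of parallel $(1,0)$-forms is $j$-invariant, so the Poisson bracket is non-degenerate on functions of weight $1$. Their Hamiltonian fields lower the weight, hence generate an algebraic action of a vector group $W$ by isometries. This gives the product, with $Y_0$ the common zero set of the functions of weight $1$.

All positive weights on $Y_0$ exceed $1$, and the bracket has weight $-2$. So all brackets vanish at its vertex. ∎

*Proof of Theorem 1.1.* We may assume that $\Gamma$ acts faithfully. Let $x$ be a general point of $C$. By 2.1, near $x$ the set $A\cap B$ is the preimage of the leaf of $X/\Gamma$ through the image of $x$.

By Theorem 2.2, the germ of $X/\Gamma$ at that point is the germ of a hyperkähler cone $Y$. Let $Y'\to Y$ be the quasi-étale cover given by the universal cover of $Y_{\rm reg}$, with Galois group $\Gamma'$. The germ $(X,x)$ is a finite quotient of the germ of $Y'$. Write $Y'=W\times Y_0$ as in Lemma 6.4. The group $\Gamma'$ acts on both factors, and $(Y_0)_{\rm reg}$ is simply connected.

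Choose branches $A'$ and $B'$ of the preimages of $A$ and $B$ in $Y'$. They are components of preimages of leaf closures of $Y$, hence closures of $\Gamma'$-strata. Every leaf of $Y'$ is the product of $W$ with a leaf of $Y_0$. Therefore
$$A'=W_1\times A_0,\qquad B'=W_2\times B_0,$$
where $W_1,W_2$ are linear subspaces and $A_0,B_0$ are closures of strata of $Y_0$.

The intersection $A'\cap B'$ lies over the leaf of $Y$ through the vertex. So it is contained in the leaf $W\times\{0\}$ of $Y'$, and $A_0\cap B_0=\{0\}$. By Proposition 6.2, $\dim A_0+\dim B_0\le\dim Y_0$. Hence
$$\dim C\ge\dim(W_1\cap W_2)\ge\dim W_1+\dim W_2-\dim W\ge\dim A+\dim B-\dim X .\qquad∎$$

### 6.3. Exceptional divisors and reflections

*Proof of Corollary 1.2.* By 2.1, Theorem 1.1 can be applied repeatedly. So every component of an intersection of $k$ closures of codimension two strata has codimension at most $2k$.

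A symplectic resolution is semismall [Ka]. Hence it maps each exceptional divisor onto the closure of a codimension two leaf. This proves (1).

In (2), the codimension two components of the fixed loci of the generators are closures of $\Gamma$-strata. So $X^\Gamma$ has a component of codimension at most $2k$. Take a chart (2.1) at a general point of this component. The group acts trivially on $U$, hence faithfully on $\Sigma$, and $\dim\Sigma\le2k$.

By Theorem 2.2 and Lemma 6.4, the slice $\Sigma/\Gamma$ is the germ of a hyperkähler cone. So is its quasi-étale cover $\Sigma$. The group $\Gamma$ is a quotient of the fundamental group of the smooth locus of $\Sigma/\Gamma$. For a klt singularity, this fundamental group has an abelian subgroup whose index is bounded in terms of the dimension [BFMS]. The last assertion follows. ∎
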